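# Capacity characterizations of the parabolic Harnack inequality and of Hölder regularity for non-local Dirichlet forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an arbitrary regular Dirichlet form without killing, we prove that the parabolic Harnack inequality is equivalent to the conjunction of volume doubling, the Poincaré inequality, the capacity upper bound and upper jump smoothness. No cutoff Sobolev or generalized capacity inequality is needed, and nothing is assumed in advance about volume growth or the jump measure. Under volume doubling we also characterize parabolic Hölder regularity. Here upper jump smoothness is replaced by an averaged tail bound, which is weaker than the usual pointwise bound and is also necessary.

## 1. Introduction

### 1.1 Setting

Let $(M,d)$ be a metric space with at least two points in which balls are precompact. Let $\mu$ be a Radon measure of full support, and $(\mathcal E,\mathcal F)$ a regular Dirichlet form on $L^2(\mu)$ without killing part. We take elements of $\mathcal F$ to be quasi-continuous and Borel, so that
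$$\mathcal E(f,g)=\Gamma(f,g)(M)+\iint (f(x)-f(y))(g(x)-g(y))\,dj(x,y).\tag{1.1}$$
Here $\Gamma$ is the energy measure of the strongly local part and $j$ is the symmetric jump measure. Either may vanish. For a Borel set $E$ put
$$\mathcal E_E(f)=\Gamma(f,f)(E)+\iint_{E\times E}(f(x)-f(y))^2dj,\qquad \mathcal E(f)=\mathcal E_M(f).$$

Fix a scale function $W$. This means that each $W(x,\cdot)$ is continuous and strictly increasing, and that for some $0<\beta_1\le\beta_2$,
$$C^{-1}(R/r)^{\beta_1}\le \frac{W(x,R)}{W(y,r)}\le C(R/r)^{\beta_2}\qquad(0<r\le R,\ d(x,y)\le R).$$
For an open ball $B=B(x,r)$ write $aB=B(x,ar)$, $V(x,r)=\mu(B)$, $W(B)=W(x,r)$, and
$$\mathfrak c(B)=\mathfrak c(x,r)=\mu(B)/W(B).$$
The $\mu$-mean of $f$ over $B$ is $f_B$. A ball is *admissible* if its radius is less than $\bar R=2\operatorname{diam}M$.

We use the analytic notion of solution from [L1, L2]. For open $U$, let $\mathcal F(U)$ consist of the elements of $\mathcal F$ that vanish quasi-everywhere (q.e.) off $U$. Let $\mathcal F'(B)$ consist of the Borel functions $v$ that agree near $\overline B$ with an element of $\mathcal F$ and satisfy $\iint_{B\times M}(v(x)-v(y))^2dj<\infty$. For such $v$ and $\varphi\in\mathcal F(B)$, (1.1) defines $\mathcal E(v,\varphi)$.

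A jointly measurable $u:(t_1,t_2]\to\mathcal F'(B)$ is *caloric* in $(t_1,t_2]\times B$ if $t\mapsto u(t)|_B$ is weakly continuous in $L^2(B)$ and, outside a finite set of times, is weakly differentiable with
$$\tfrac d{dt}(u(t),\varphi)+\mathcal E(u(t),\varphi)=0\qquad(\varphi\in\mathcal F(B)).$$
In [L1, L2] the equation is also required for left derivatives at the exceptional times. All solutions we construct have this property, so our theorems hold with either convention.

As in the Harnack inequalities of [L2], *caloric functions are always assumed bounded on their cylinder*. On a cylinder, $\operatorname{esup}$ means $\sup_t\operatorname{esup}_x$, and likewise for $\operatorname{einf}$. If $dj=J(x,dy)\,d\mu(x)$ and $f\ge0$, put
$$\operatorname{Tail}(f;I,U,D)=\int_I\operatorname*{esup}_{x\in U}\int_{D^c}f(t,y)\,J(x,dy)\,dt .$$

### 1.2 The conditions

The following regularity properties are required for all admissible $B=B(x_0,R)$, with constants independent of $B$.

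**(PHI⁰)** There are $0<\delta_1<\delta_2<\delta_3<\delta_4$, $\lambda_0\in(0,1)$ and $\lambda_1>0$ such that the following holds with $T=W(\lambda_1B)$. If $u$ is caloric in $(0,\delta_4T]\times B$ and non-negative on $(0,\delta_4T]\times M$, then
$$\operatorname*{esup}_{(\delta_1T,\delta_2T]\times\lambda_0B}u\le C\operatorname*{einf}_{(\delta_3T,\delta_4T]\times\lambda_0B}u .$$

**(wPH)** The same statement, with the supremum replaced by the mean over that cylinder.

**(PHI⁺)** A kernel $J(x,dy)$ exists, and there are $\delta>0$ and $\lambda_0\in(0,1)$ such that the following holds with $T=\delta W(B)$. If $u$ is caloric and non-negative in $(0,4T]\times B$, then
$$\operatorname*{esup}_{(T,2T]\times\lambda_0B}u+\operatorname{Tail}\big(u_+;(T,2T],\tfrac23\lambda_0B,\lambda_0B\big)\le C\Big(\operatorname*{einf}_{(3T,4T]\times\lambda_0B}u+\operatorname{Tail}\big(u_-;(0,4T],\tfrac34B,B\big)\Big).$$

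**(PHI)** The same statement without the tail on the left.

**(PHR)** There is $\zeta>0$ with the following property. If $u$ is caloric in $(t_0-W(B),t_0]\times B$ and $|u|\le1$ on $(t_0-W(B),t_0]\times M$, then
$$\operatorname*{esup}_{Q(r)}u-\operatorname*{einf}_{Q(r)}u\le C(r/R)^\zeta\qquad(0<r\le R),$$
where $Q(r)=(t_0-W(x_0,r),t_0]\times B(x_0,r)$.

The structural conditions are as follows.

**(VD)** $V(x,2r)\le CV(x,r)$ for all $x$ and $r$.

**(PI)** There is $\Lambda\ge1$ such that $\int_B(f-f_B)^2d\mu\le CW(B)\,\mathcal E_{\Lambda B}(f)$ whenever $f\in\mathcal F$ and $\Lambda B$ is admissible.

**(Cap)** For each admissible $B$ there is $\phi\in\mathcal F\cap C_c(B)$ with $1_{\frac12B}\le\phi\le1$ and $\mathcal E(\phi)\le C\mathfrak c(B)$.

**(UJS)** $dj=J(x,y)\,d\mu(x)d\mu(y)$, and for a.e. $(x,y)$,
$$J(x,y)\le \frac C{V(x,r)}\int_{B(x,r)}J(z,y)\,d\mu(z)\qquad(0<r\le d(x,y)/2).$$

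**(AT)** (*Averaged tail bound.*) There is $\theta>0$ such that
$$j\big(B(x,r)\times B(x,R)^c\big)\le C(r/R)^\theta\,\mathfrak c(x,r)\qquad(x\in M,\ 0<2r\le R).$$

The usual pointwise tail condition **(TJ)** says that $J(x,B^c)\le C/W(B)$ for a.e. $x\in\frac12B$. It implies (AT) with $\theta=\beta_1$.

### 1.3 Previous results

Chen, Kumagai and Wang [CKW1, CKW2] characterized the parabolic Harnack inequality for non-local forms by means of cutoff Sobolev inequalities. They assumed (VD) and reverse volume doubling (RVD). For pure jump forms under (VD), Liu and Murugan [LM] showed that the inequality forces a jump kernel to exist. The inequality (PHI⁺) originates in [KW].

Assuming (VD), (RVD) and the existence of $J(x,dy)$, Liu [L2] proved
$$(\mathrm{PHI}^0)\Leftrightarrow(\mathrm{PHI})\Leftrightarrow(\mathrm{PHI}^+)\Leftrightarrow(\mathrm{wPH}_1)+(\mathrm{UJS})\Leftrightarrow(\mathrm{PI})+(\mathrm{Gcap})+(\mathrm{UJS}).$$
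Here (wPH₁) is a stronger version of (wPH) for supersolutions. The generalized capacity condition (Gcap) asks, for every bounded $f\in\mathcal F+\mathbb R$, for a cutoff $\phi$ such that $\mathcal E(\phi,f^2\phi)$ is controlled by $\int f^2$. Assuming also (TJ), Liu [L1] showed that (PI)+(Gcap) is equivalent to Hölder regularity together with two-sided exit time bounds.

The *resistance conjecture* of Grigor'yan, Hu and Lau asks whether such cutoff conditions can be replaced by (Cap).

- Eriksson-Bique [EB] proved it for $j=0$.
- Murugan [Mu] proved the analogue for pure jump forms with the two-sided bound $J(x,y)\asymp V(x,d(x,y))^{-1}W(x,d(x,y))^{-1}$.
- Yang [Y, Remark 2.3] notes that the replacement is also possible for pure jump forms with (VD), (PI), a pointwise tail bound, a chain condition, and $J(z,x)\le C(1\vee \frac{d(z,y)}{d(z,x)})^aJ(z,y)$. The last condition is much stronger than (UJS).

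For the parabolic Harnack inequality of general pure jump processes and of diffusions with jumps, the question is posed as open in [Mu, §1, items (v) and (vi)].

### 1.4 New results

**Theorem 1.** *In the setting of §1.1, with no further assumption, the following are equivalent:*

- (a) (PHI⁰);
- (b) (PHI);
- (c) (PHI⁺);
- (d) (VD)+(wPH)+(UJS);
- (e) (VD)+(PHR)+(UJS);
- (f) (VD)+(PI)+(Cap)+(UJS).

The main point is (f), which settles the resistance conjecture for the parabolic Harnack inequality for all regular Dirichlet forms without killing. The theorem also removes the three standing hypotheses of [L2]. (RVD) is not needed, while (VD) and the existence of a jump kernel become conclusions. Remark 6.2 shows that (wPH₁) may be used in (d).

**Theorem 2.** *Assume* (VD). *Then*
$$(\mathrm{PHR})\iff(\mathrm{PI})+(\mathrm{Cap})+(\mathrm{AT})\iff(\mathrm{wPH})+(\mathrm{AT}).$$

Compared with [L1], this replaces (Gcap) by (Cap), drops (RVD) and the exit time bounds, and replaces the assumption (TJ) by a necessary condition.

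**Example.** On $\mathbb R^n$ with $n\ge3$ and $W(x,r)=r^2$, fix a unit vector $e$ and let
$$\mathcal E(f)=\int|\nabla f|^2dx+\int(f(x+e)-f(x))^2d\sigma(x),\qquad \mathcal F=H^1(\mathbb R^n).$$
Take for $\sigma$ either surface measure on the unit sphere, or $|x|^{-a}1_{\{|x|<1\}}dx$ with $0<a\le2$. By the trace and Hardy inequalities, $\mathcal E(f)\asymp\int|\nabla f|^2$. So (VD), (PI) and (Cap) hold. Condition (TJ) fails, and for surface measure there is not even a kernel $J(x,dy)$.

All jumps have length one, so (AT) amounts to $\sigma(B(x,r))\le Cr^{n-2+\theta}$ for $r\le1$. By Theorem 2, (PHR) holds for surface measure and for $a<2$, and fails for $a=2$.

**Methods.** Section 3 adapts Eriksson-Bique's Whitney blending, first used for jump forms by Murugan. In place of pointwise kernel bounds, we control long jumps by a trace inequality for Morrey-type measures. Such inequalities go back to D. R. Adams; compare also Anttila's cutoff energy condition, discussed in [EB]. We then use Widman's hole filling, De Giorgi iteration, and the classical arguments of Nash and Moser. Section 7 draws on the necessity arguments of [SC, BBK, CKW1, LM, L2]. None of the theorems of §1.3 is used in the proofs.

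## 2. Preliminaries

The letters $C,c$ denote positive constants that depend only on the constants in the hypotheses, unless stated otherwise. Under (VD) there is $\alpha>0$ such that $V(x,R)\le C(R/r)^\alpha V(y,r)$ for $r\le R$ and $d(x,y)\le R$. We write $E^\rho=\bigcup_{x\in E}B(x,\rho)$.

We use the following standard facts from [FOT].

- If $N$ has capacity zero, then $j(N\times M)=0$.
- An inequality between quasi-continuous functions that holds a.e. on an open set holds q.e. there.
- The form $(\mathcal E,\mathcal F(U))$ is regular on $U$. Its semigroup $P^U_t$ and resolvent $G^U_\lambda$ increase with $U$. We apply them to restrictions to $U$, and put $P_t=P_t^M$.
- On $\mathcal F'=\mathcal F+\mathbb R$, the seminorm $\mathcal E_E^{1/2}$ does not increase under composition with 1-Lipschitz maps. For open $E$, it depends only on $f|_E$ modulo constants.

We also use two elementary iteration lemmas [G, Lemmas 6.1 and 7.1].

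**(I1)** Let $\Phi\ge0$ be bounded and $0\le\vartheta<1$. If $\Phi(a)\le\vartheta\Phi(b)+L(b-a)^{-N}$ for all $a_0\le a<b\le b_0$, then $\Phi(a_0)\le C(\vartheta,N)L(b_0-a_0)^{-N}$.

**(I2)** Let $Y_n\ge0$, $b>1$ and $q>0$. If $Y_{n+1}\le Lb^nY_n^{1+q}$ for $n\ge1$ and $Y_1\le c(b,q)L^{-1/q}$, then $Y_n\to0$.

For bounded $f,h\in\mathcal F'$, the Leibniz rule and a direct expansion of the jump part give
$$\mathcal E(fh)-\mathcal E(h,f^2h)=\int h^2d\Gamma(f,f)+\iint h(x)h(y)(f(x)-f(y))^2dj.\tag{2.1}$$
Suppose that $\inf h>0$, and that $\phi\in\mathcal F$ is bounded and equals $1$ on an open set $U$. Take $f=\phi/h$ and use $(a-b)^2/(ab)\ge\log^2(a/b)$. This gives
$$\mathcal E(h,\phi^2/h)\le\mathcal E(\phi)-\mathcal E_U(\log h).\tag{2.2}$$

**Lemma 2.1 (comparison).** *Let $u$ be caloric in $(t_1,t_2]\times B$, and let $t_1<s<t\le t_2$. Let $U,D$ be open with $\overline U\subset D\subset B$, and suppose $u\ge0$ on $[s,t]\times D$. Let $0\le g\in L^\infty(U)$. Let $G$ be a measurable function on $(s,t)$ with $G_-$ integrable and*
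$$G(\tau)\le2\iint_{U\times D^c}P^U_{t-\tau}g(x)\,u(\tau,y)\,dj .$$
*Then $(u(t),g)\ge(P^U_{t-s}u(s),g)+\int_s^tG$.*

*In particular, a.e. on $U$,*
$$u(t)\ge P^U_{t-s}u(s)\qquad\text{if }u\ge0\text{ on }[s,t]\times M,\tag{2.3}$$
$$u(t)\ge P^U_{t-s}u(s)-2\operatorname{Tail}(u_-;(s,t],U,D)\qquad\text{if }j\ll\mu\otimes\mu.\tag{2.4}$$

*Proof.* Let $\mathcal L$ be the generator of $P^U$, and put $F(\tau)=(u(\tau),P^U_{t-\tau}g)$. This function is continuous on $[s,t]$. Write $v=u(\tau)$ and $\varphi=P^U_{t-\tau}g$. Outside a finite set of times,
$$F'(\tau)=(v,-\mathcal L\varphi)-\mathcal E(v,\varphi).$$
Choose $\chi\in\mathcal F\cap C_c(D)$ with $0\le\chi\le1$ and $\chi=1$ near $\overline U$. Then $0\le\chi v\in\mathcal F$, so
$$(\chi v,\varphi-P^U_h\varphi)\ge(\chi v,\varphi-P_h\varphi).$$
Dividing by $h$ and letting $h\downarrow0$ gives $(v,-\mathcal L\varphi)\ge\mathcal E(\chi v,\varphi)$. Hence
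$$F'(\tau)\ge-\mathcal E((1-\chi)v,\varphi)=2\iint\varphi(x)(1-\chi(y))v(y)\,dj\ge G(\tau).$$
Since $F$ is continuous and is differentiable off a finite set, $F(t)-F(s)\ge\int_s^tG$.

For (2.3), take $G=0$. For (2.4), we may assume the tail is finite, and we use $\|P^U_{t-\tau}g\|_1\le\|g\|_1$. ∎

**Lemma 2.2** (as in [L2]). (VD)+(Cap)+(UJS) *implies* (TJ), *and hence* (AT).

*Proof.* Let $B$ be admissible with radius $R$; otherwise $B^c=\emptyset$. For $x\in\frac12B$, let $\phi$ be given by (Cap) for $B(x,R/4)$. For a.e. such $x$, (UJS) gives
$$J(x,B^c)\le \frac{C\,j(B(x,R/8)\times B^c)}{V(x,R/8)}\le\frac{C\,\mathcal E(\phi)}{V(x,R/8)}\le\frac C{W(B)}.\qquad∎$$

## 3. Localization without a cutoff Sobolev inequality

*In Sections 3–5 we assume* (VD), (PI), (Cap) *and* (AT). We may take $\theta\le\beta_1$.

Define the measures
$$\nu_\rho(E)=j\{(x,y):x\in E,\ d(x,y)\ge\rho\}.$$
They charge no set of capacity zero, and
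$$\nu_\rho(B(x,r))\le C\max\{(r/\rho)^\theta,(r/\rho)^{\beta_2}\}\,\mathfrak c(x,r).\tag{3.1}$$
For $r\le\rho/4$ this follows from (AT) with $R=\rho/2$. For larger $r$, cover $B(x,r)$ by balls of radius $\rho/4$ with bounded overlap.

**Lemma 3.1 (trace inequality).** *Let $m$ be a finite measure on a bounded Borel set $E$ that charges no set of capacity zero. Let $\Lambda r<\bar R$, and suppose that*
$$m(B(x,s))\le L(s/r)^\theta\mathfrak c(x,s)\qquad(x\in E,\ 0<s\le r).$$
*Then, for $f\in\mathcal F'$,*
$$\int_E(f(x)-f_{B(x,r)})^2dm(x)\le CL\,\mathcal E_{E^{\Lambda r}}(f).$$

*Proof.* Approximating in $\mathcal F$ and q.e., and using Fatou's lemma, we may assume $f\in\mathcal F\cap C_c(M)$. Put $U=E^{\Lambda r}$, and define a measure $\sigma$ on $U$ by
$$\sigma(X)=\Gamma(f,f)(X)+\iint_{X\times U}(f(x)-f(y))^2dj.$$
Its total mass is $\mathcal E_U(f)$. For $x\in E$ and $s\le r$, (PI) and (VD) give
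$$|f_{B(x,s/2)}-f_{B(x,s)}|^2\le C\sigma(B(x,\Lambda s))/\mathfrak c(x,s).$$
Let $\{x_i\}$ be a maximal $s$-separated subset of $E$. By bounded overlap,
$$\int_E|f_{B(x,s/2)}-f_{B(x,s)}|^2dm\le C\sum_i\frac{m(B(x_i,s))}{\mathfrak c(x_i,s)}\,\sigma(B(x_i,2\Lambda s))\le CL(s/r)^\theta\mathcal E_U(f).$$
Sum the square roots over $s=2^{-k}r$, $k\ge0$, and use $f_{B(x,s)}\to f(x)$ as $s\to0$. ∎

Let $D$ be a ball of radius $r$ such that $2\Lambda D$ is admissible. For $x\in D$, (PI) on $2D$ gives $|f_{B(x,r)}-f_D|^2\le C\mathcal E_{2\Lambda D}(f)/\mathfrak c(D)$. Therefore Lemma 3.1 and (3.1) yield
$$\int_D(f-f_D)^2d\nu_r\le C\,\mathcal E_{2\Lambda D}(f).\tag{3.2}$$

Fix an admissible ball $B=B(x_0,R)$ and write $B_s=B(x_0,s)$.

**Lemma 3.2 (localization).** *Let $0<a<b\le R$, and put*
$$\rho=(b-a)/5,\qquad s=a+2\rho,\qquad A=B_{s+2\rho}\setminus B_{s-\rho}.$$
*For every $f\in\mathcal F'$ with $0\le f\le1$ there is $w\in\mathcal F(B_{s+\rho})$ such that $0\le w\le f$, $w=f$ on $B_s$, and*
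$$\mathcal E_A(w)\le C\,\mathcal E_{B_b\setminus B_a}(f)+\frac{C(R/\rho)^{\beta_2}}{W(B)}\int_{B_b}f^2d\mu.\tag{3.3}$$

*Proof.* **Step 1: a truncated Whitney cover.** For $0<\varepsilon<\rho/4$ let
$$r(x)=\frac1{16\Lambda}\min\big\{\rho,\ \max\{\varepsilon,\ d(x,x_0)-s\}\big\}.$$
This function is $(16\Lambda)^{-1}$-Lipschitz. Choose a maximal family $x_1,x_2,\dots$ with $d(x_i,x_k)\ge\frac12\max(r_i,r_k)$ for $i\ne k$, where $r_i=r(x_i)$. Bounded sets contain only finitely many $x_i$. By maximality, the balls $D_i=B(x_i,r_i)$ cover $M$.

On $D_i^*=8\Lambda D_i$ we have $r_i/2\le r(\cdot)\le3r_i/2$. By (VD), the balls $D_i^*$ therefore have bounded overlap. Their radii are at most $\rho/2$.

Write $k\sim i$ if $2D_k\cap2D_i\ne\emptyset$. In that case $r_k\le2r_i$ and $D_k\subset8D_i$. Each $i$ has boundedly many such neighbours.

Let $\phi_i$ be given by (Cap) for $2D_i$, and put $\psi_i=\phi_i\prod_{k<i}(1-\phi_k)$. Only the factors with $k\sim i$ matter. Thus
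$$0\le\psi_i\in\mathcal F\cap C_c(2D_i),\qquad\sum_i\psi_i=1,\qquad\mathcal E(\psi_i)\le C\mathfrak c(D_i).$$
Set $a_i=f_{D_i}$ if $x_i\in B_{s+\rho/2}$, and $a_i=0$ otherwise. The finite sum $w_\varepsilon=\sum_ia_i\psi_i$ lies in $\mathcal F\cap C_c(B_{s+\rho})$, and $0\le w_\varepsilon\le1$.

**Step 2: estimates on one ball.** Call $i$ *inner* if $x_i\in B_{s+\rho/4}$. If $i$ is inner, then $a_k=f_{D_k}$ for all $k\sim i$. If $i$ is not inner, then $r_i\ge\rho/(64\Lambda)$. Put
$$e_i=\mathcal E_{D_i^*}(f)+\frac{1_{\{i\text{ not inner}\}}}{W(D_i)}\int_{D_i}f^2d\mu .$$
For $k\sim i$ we have $|a_k-f_{D_i}|^2\le Ce_i/\mathfrak c(D_i)$. When $a_k=f_{D_k}$, this follows from (PI) on $8D_i$. Otherwise $a_k=0$ and $i$ is not inner, and it follows from Jensen's inequality.

On $2D_i$ we have $w_\varepsilon-f_{D_i}=\sum_{k\sim i}(a_k-f_{D_i})\psi_k$. Hence
$$\mathcal E_{2D_i}(w_\varepsilon)\le Ce_i,\qquad\sup_{2D_i}|w_\varepsilon-f_{D_i}|^2\le Ce_i/\mathfrak c(D_i).$$
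Combining the second bound with (3.1), (3.2) and (PI), we get
$$\int_{D_i}(w_\varepsilon-f)^2d\nu_{r_i}\le Ce_i,\qquad\int_{D_i}(w_\varepsilon-f)^2d\mu\le CW(D_i)\,e_i.\tag{3.4}$$

**Step 3: summation.** Let $E\subset B_{s+2\rho}$ be Borel. Call a pair $(x,y)$ *far* if it lies in none of the sets $2D_i\times2D_i$. If $(x,y)$ is far and $x\in D_i$, then $d(x,y)\ge r_i$. For far pairs we use
$$(w_\varepsilon(x)-w_\varepsilon(y))^2\le3(w_\varepsilon-f)(x)^2+3(f(x)-f(y))^2+3(w_\varepsilon-f)(y)^2 .$$
By the symmetry of $j$,
$$\mathcal E_E(w_\varepsilon)\le3\mathcal E_E(f)+\sum_{i:\,2D_i\cap E\ne\emptyset}\Big(\mathcal E_{2D_i}(w_\varepsilon)+6\int_{D_i}(w_\varepsilon-f)^2d\nu_{r_i}\Big).$$
Each summand is at most $Ce_i$, and the corresponding ball $D_i^*$ lies in $E^\rho\subset B_b$. Bounded overlap gives
$$\mathcal E_E(w_\varepsilon)\le C\mathcal E_{E^\rho}(f)+\frac{C(R/\rho)^{\beta_2}}{W(B)}\int_{B_b}f^2d\mu.\tag{3.5}$$

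**Step 4: the limit.** We have
$$\mathcal E(w_\varepsilon)\le\mathcal E_{B_{s+2\rho}}(w_\varepsilon)+2\nu_\rho(B_{s+\rho}).$$
By (3.5), the family $w_\varepsilon$ is bounded in $\mathcal F(B_{s+\rho})$. Let $w_0\ge0$ be a weak limit along a sequence $\varepsilon\to0$.

If $D_i$ meets $B_s$, then $i$ is inner and $r_i\le\varepsilon$. So (3.4) gives
$$\int_{B_s}(w_\varepsilon-f)^2d\mu\le C(\varepsilon/R)^{\beta_1}W(B)\mathcal E(f)\to0.$$
Thus $w_0=f$ on $B_s$.

The functional $\mathcal E_A$ is convex and continuous, hence weakly lower semicontinuous. Since $A^\rho\subset B_b\setminus B_a$, (3.5) gives (3.3) for $w_0$. Finally take $w=w_0\wedge f$, for which $\mathcal E_A(w)^{1/2}\le\mathcal E_A(w_0)^{1/2}+\mathcal E_A(f)^{1/2}$. ∎

## 4. A mean value inequality and the exit estimate

**Proposition 4.1.** *There is $\gamma>0$ with the following property. Let $B$ be admissible. Let $v\in\mathcal F'$ satisfy $0\le v\le1$ on $M$, and $\mathcal E(v,\varphi)\le0$ for all $0\le\varphi\in\mathcal F(B)$. Then*
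$$\operatorname*{esup}_{\frac12B}v\le C(v_B)^\gamma.$$

*Proof.* Keep the notation $B=B(x_0,R)$ and $B_s=B(x_0,s)$. Put $N=\beta_2+1$, and define a measure on $B$ by
$$m=\frac{\mu}{\mu(B)}+\frac1{\mathfrak c(B)}\sum_{n\ge0}2^{-Nn}\nu_{2^{-n}R}.$$
By (3.1), $m(B)\le C$. Also, for $x\in B$ and $r,\rho\le R$,
$$\mathfrak c(B)\,m(B(x,r))\le C(r/R)^\theta\mathfrak c(x,r),\qquad \nu_\rho|_B\le(2R/\rho)^N\mathfrak c(B)\,m.\tag{4.1}$$
Fix $k\in[0,1)$, and write
$$f=(v-k)_+,\qquad\Phi(a)=\mathcal E_{B_a}(f)/\mathfrak c(B),\qquad Y(k,a)=m(B_a\cap\{v>k\}).$$

**Step 1: an energy estimate.** Let $0<a<b\le R$, and take $\rho,s,A,w$ from Lemma 3.2. The non-negative functions $g=(v-k)_-$ and $w$ satisfy $gw=0$. Hence $\mathcal E(g+w)=\mathcal E(|g-w|)\le\mathcal E(g-w)$, that is, $\mathcal E(g,w)\le0$. Therefore
$$\mathcal E(f,w)\le\mathcal E(v,w)\le0.$$

We now bound $\mathcal E(f,w)$ from below. The local part on $B_s$ and the jumps within $B_s$ contribute $\mathcal E_{B_s}(f)$. The rest of the local part is carried by $A$. Any other contributing pair with $d(x,y)<\rho$ lies in $A\times A$. For the remaining pairs, the integrand is at least $-w(x)-w(y)$. Thus
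$$\mathcal E_{B_s}(f)\le\mathcal E_A(f)^{1/2}\mathcal E_A(w)^{1/2}+2\int_{B_b}f\,d\nu_\rho .$$
Since $\mathcal E_{B_b\setminus B_a}\le\mathcal E_{B_b}-\mathcal E_{B_a}$, (3.3) and (4.1) give
$$\Phi(a)\le C_1(\Phi(b)-\Phi(a))+C\Big(\frac R{b-a}\Big)^NY(k,b).$$
Add $C_1\Phi(a)$ to both sides, divide by $1+C_1$, and apply (I1). This yields
$$\Phi(a)\le C\Big(\frac R{b-a}\Big)^NY(k,b)\qquad(0<a<b\le R).\tag{4.2}$$

**Step 2: level sets.** Let $k<l\le1$ and $Z=\mu(B)^{-1}\int_{B_b}f\,d\mu$. Put $q=\theta/\alpha$ and $N'=N+2+q$. We claim that
$$Y(l,a)\le C\Big(\frac{R}{(l-k)(b-a)}\Big)^{N'}Z^q\,Y(k,b).\tag{4.3}$$
If $Z=0$, then $f=0$ q.e. on $B_b$ and the claim is trivial. Assume $Z>0$.

For $x\in B_a$ and $r\le b-a$, (VD) gives $f_{B(x,r)}\le C_2(R/r)^\alpha Z$. Define $r$ by $C_2(R/r)^\alpha Z=(l-k)/2$.

Suppose first that $r\le(b-a)/(2\Lambda)$. Then $f(x)-f_{B(x,r)}\ge(l-k)/2$ on $B_a\cap\{v>l\}$. By Lemma 3.1, (4.1) and (4.2),
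$$Y(l,a)\le\frac{C(r/R)^\theta}{(l-k)^2}\,\Phi\Big(\frac{a+b}2\Big)\le\frac{C(r/R)^\theta}{(l-k)^2}\Big(\frac R{b-a}\Big)^NY(k,b).$$
If $r>(b-a)/(2\Lambda)$, the final bound still holds, because $Y(l,a)\le Y(k,b)$ and $N\ge\theta$. Substituting the value of $r$ proves (4.3).

**Step 3: iteration.** For $\eta\in(0,1]$ let
$$Y_n=Y\big(\eta(1-2^{-n}),\ \tfrac R2(1+2^{-n})\big).$$
Apply (4.3) to consecutive levels. In the first step, $Z=v_B$ and $Y_0\le C$. In the later steps, $Z\le Y_n$. Hence
$$Y_1\le C\eta^{-N'}(v_B)^q,\qquad Y_{n+1}\le C\eta^{-N'}4^{N'n}Y_n^{1+q}.$$
Define $\gamma$ by $1/\gamma=N'(1+q)/q^2$. If $v_B\le c\eta^{1/\gamma}$, then (I2) gives $Y_n\to0$, so $v\le\eta$ a.e. on $\frac12B$. This proves the proposition. ∎

**Proposition 4.2.** *For admissible $B$ and $t>0$,*
$$1-P^B_t1\le C(t/W(B))^\gamma\quad\text{a.e. on }\tfrac14B.\tag{4.4}$$

*Proof.* Put $\lambda=1/t$, $h=\lambda G^B_\lambda1$ and $v=1-h$. Then $0\le v\le1$, and $\mathcal E(v,\varphi)=-\lambda(v,\varphi)$ for $\varphi\in\mathcal F(B)$. With $\phi$ from (Cap), (2.2) gives
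$$\frac\lambda2\int_{\frac12B}v\,d\mu\le\mathcal E\Big(1+h,\frac{\phi^2}{1+h}\Big)\le\mathcal E(\phi)\le C\mathfrak c(B).$$
Proposition 4.1 on $\frac12B$ now gives $v\le C(t/W(B))^\gamma$ on $\frac14B$. Finally,
$$v=\int_0^\infty\lambda e^{-\lambda s}(1-P_s^B1)\,ds\ge e^{-1}(1-P_t^B1).\qquad∎$$

Fix $\tau_0\in(0,1)$ such that, for every admissible $B$,
$$P_t^B1\ge\tfrac12\quad\text{on }\tfrac14B\quad\text{for }t\le\tau_0W(B).\tag{4.5}$$

## 5. Heat kernel bounds and Hölder regularity

**Lemma 5.1.** *For admissible $B$ and $t>0$,*
$$\|P^B_t\|_{L^1\to L^\infty}\le\frac C{\mu(B)}\Big(1+\frac{W(B)}t\Big)^{\alpha/\beta_1}.$$

*Proof.* Let $R$ be the radius of $B$, and let $r\le R/\Lambda$. Apply (PI) on the balls of radius $r$ centred at a maximal $r$-separated subset of $B$. For $f\in\mathcal F(B)$ this gives
$$\|f\|_2^2\le C(r/R)^{\beta_1}W(B)\mathcal E(f)+C(R/r)^\alpha\|f\|_1^2/\mu(B).$$
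Let $g\in L^2(B)$ with $\|g\|_1=1$, and put $y(t)=\mu(B)\|P_t^Bg\|_2^2$. While $y$ exceeds a large constant, apply the inequality to $P_t^Bg$, choosing $r$ so that $C(R/r)^\alpha=y/2$. We obtain $y'\le-c\,y^{1+\beta_1/\alpha}/W(B)$. Since $y$ is non-increasing, $y(t)\le C(1+W(B)/t)^{\alpha/\beta_1}$. Duality and the semigroup property finish the proof. ∎

From now on, $K=8\Lambda$.

**Proposition 5.2.** *For each $L\ge1$ there is $c_L>0$ with the following property. If $KB$ is admissible, $L^{-1}\le t/W(B)\le L$, and $f\ge0$ is bounded, then*
$$P_t^{KB}f\ge c_L\,f_B\quad\text{a.e. on }B.$$

*Proof.* First let $\tau\le t/W(B)\le\tau_0$, and allow constants to depend on $\tau$. We may assume that $f$ vanishes off $B$ and $f_B=1$. Put $u(s)=P_s^{KB}f$ and $I=[t/4,3t/4]$.

For $s\in I$, Lemma 5.1 gives $u(s)\le C$, and (4.5) gives
$$\int_{4B}u(s)\,d\mu\ge(f,P_s^{4B}1)\ge\mu(B)/2 .$$
Hence $\mu(4B\cap\{u(s)\ge c_1\})\ge c\mu(B)$ for some constant $c_1>0$.

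Let $0<\varepsilon<c_1/2$ and $g(s)=\log(u(s)+\varepsilon)$. Take $\phi$ from (Cap) for $KB$. By (2.2),
$$\frac d{ds}\int\phi^2g(s)\,d\mu\ge\mathcal E_{4\Lambda B}(g(s))-\mathcal E(\phi).$$
Therefore
$$\int_I\mathcal E_{4\Lambda B}(g(s))\,ds\le C\mu(B)\big(1+\log(1+C/\varepsilon)\big).$$
The values of $g(s)$ on $\{u(s)<\varepsilon\}$ and on $\{u(s)\ge c_1\}$ differ by at least $\log(c_1/(2\varepsilon))$. So (PI) on $4B$ gives
$$\mu(B\cap\{u(s)<\varepsilon\})\,\log^2\frac{c_1}{2\varepsilon}\le CW(B)\,\mathcal E_{4\Lambda B}(g(s)).$$
Integrate over $I$. For a sufficiently small $\varepsilon=\varepsilon(\tau)$, we find that $u\ge\varepsilon$ on at least three quarters of $I\times B$.

The same holds for $\tilde u(t-s)$, where $\tilde u$ comes from any other function $\tilde f$ of the same kind. Hence
$$(P_t^{KB}f,\tilde f)=\frac1{|I|}\int_I(u(s),\tilde u(t-s))\,ds\ge\frac{\varepsilon^2}2\mu(B).$$
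Since $\tilde f$ is arbitrary, $P_t^{KB}f\ge\varepsilon^2/2$ a.e. on $B$.

For general $t$, put $n=\lceil L/\tau_0\rceil$ and apply this bound $n$ times, with time $t/n$ and $\tau=1/(nL)$. ∎

**Proposition 5.3.** (wPH) *and* (PHR) *hold.*

*Proof.* (wPH) follows from (2.3) with $U=\frac12B$ and Proposition 5.2 for the ball $\frac1{2K}B$.

For (PHR) we may assume $0\le u\le1$, since constants are caloric. For small $\sigma>0$ put $B^n=\sigma^nB$. For $n\ge1$, let $a_n$ and $b_n$ be the essential infimum and supremum of $u$ on $Q(\sigma^nR)$. Put $a_0=0$, $b_0=1$ and $\omega_n=b_n-a_n$. We take $\sigma\le1/(2K)$ so small that $2W(B^{n+1})<W(B^n)$ for all $n$. The constants below do not depend on $\sigma$.

Fix $n\ge1$. Let $s=t_0-2W(B^{n+1})$ and $t_0-W(B^{n+1})<t\le t_0$. Write $P=P^{\frac12B}_{t-s}$ and $p=\gamma\beta_1$. By (4.4), for $1\le k\le n$,
$$1-P1_{B^k}\le1-P^{B^k}_{t-s}1\le C\sigma^{p(n+1-k)}\quad\text{on }B^{n+1}.$$
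This also bounds $P1_{(B^k)^c}$ and $1-P1$. On $B$ we have
$$u(s)-a_n\ge(u(s)-a_n)1_{B^{n+1}}-\sum_{k=1}^n\omega_{k-1}1_{(B^k)^c}.$$
By (2.3), $u(t)-a_n\ge P(u(s)-a_n)-(1-P1)$. Let $\bar u$ be the mean of $u(s)$ over $B^{n+1}$. Proposition 5.2 with $L=2$ now gives
$$a_{n+1}-a_n\ge c(\bar u-a_n)-C\sum_{k=1}^n\sigma^{p(n+1-k)}\omega_{k-1},$$
with $c\in(0,1)$. Adding the same inequality for $1-u$, we obtain
$$\omega_{n+1}\le(1-c)\omega_n+2C\sum_{k=1}^n\sigma^{p(n+1-k)}\omega_{k-1}.$$
Put $\xi=1-c/2$, and choose $\sigma$ so that $2C\sum_{i\ge1}(\sigma^p/\xi)^i\le c/2$. Induction gives $\omega_n\le\xi^{n-1}$ for all $n\ge0$. This implies (PHR). ∎

## 6. The Harnack inequality

**Proposition 6.1.** (VD)+(PI)+(Cap)+(UJS) *implies* (PHI⁺), *with $\lambda_0=1/(4K)$ and any $\delta>0$.*

*Proof.* By Lemma 2.2, Sections 3–5 apply. Constants may now depend on $\delta$. Let $u$, $T$ and $B=B(x_0,R)$ be as in (PHI⁺). Put $R'=R/(2K)$ and $B'=B(x_0,R')$, and let
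$$\Theta=\operatorname{Tail}\big(u_-;(0,4T],\tfrac34B,B\big),\qquad H=\operatorname*{einf}_{(3T,4T]\times\lambda_0B}u+\Theta .$$
We may assume $\Theta<\infty$.

**Step 1: mass.** Let $0<s\le2T$ and $3T<t\le4T$. By (2.4) with $U=\frac12B$ and $D=B$, and by Proposition 5.2, we have $u(t)\ge c\,u(s)_{B'}-2\Theta$ on $B'$. Hence
$$\int_{B'}u(s)\,d\mu\le C\mu(B)H\qquad(0<s\le2T).\tag{6.1}$$

**Step 2: the positive tail.** Let $E$ be a ball of radius $r\le R'/9$ with $9E\subset B'$. Let $0<s<t\le2T$ with $t-s\le\tau_0W(E)$.

Apply Lemma 2.1 with $U=8E$, $D=9E$ and $g=1_U$. By (4.5), $P^U_{t-\tau}1\ge\frac12$ on $2E$. Since $u_-=0$ on $B$, we obtain
$$\int_s^t\iint_{2E\times(9E)^c}u_+(\tau,y)\,dj\,d\tau\le\int_{8E}u(t)\,d\mu+2\mu(8E)\Theta\le C\mu(B)H.$$
By (UJS), for a.e. $(x,y)\in E\times(9E)^c$,
$$J(x,y)\le \frac{C}{\mu(E)}\int_{2E}J(z,y)\,d\mu(z).$$
Therefore
$$\operatorname{Tail}(u_+;(s,t],E,9E)\le C(R/r)^\alpha H.\tag{6.2}$$

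Cover $\frac23\lambda_0B$ by boundedly many balls $E$ of radius $\lambda_0R/27$ centred in it, so that $9E\subset\lambda_0B$. Split $(T,2T]$ into boundedly many intervals of length at most $\tau_0W(E)$. Then (6.2) bounds the tail on the left of (PHI⁺) by $CH$.

**Step 3: the supremum.** For $E,s,t$ as at the start of Step 2, let $S=\operatorname{esup}_{[s,t]\times9E}u$. Apply (2.4) to $S-u$ with $U=E$ and $D=9E$. Since $(S-u)_-\le u_+$, on $E$ we get
$$u(t)\le S(1-P^E_{t-s}1)+P^E_{t-s}u(s)+2\operatorname{Tail}(u_+;(s,t],E,9E).$$
By (4.5), Lemma 5.1, (6.1) and (6.2),
$$u(t)\le\frac S2+C\Big(1+\frac{W(E)}{t-s}\Big)^{\alpha/\beta_1}\Big(\frac Rr\Big)^\alpha H\quad\text{a.e. on }\tfrac14E.\tag{6.3}$$

For $0\le a\le1$, let $\Phi(a)$ be the essential supremum of $u$ on
$$Q_a=(T-aT/2,\,2T]\times\tfrac{1+a}2B'.$$
Let $0\le a<b\le1$ and $(t,z)\in Q_a$. Choose
$$E=B\big(z,(b-a)R'/18\big),\qquad t-s=\min\{\tau_0W(E),\,(b-a)T/2\}.$$
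Then $[s,t]\times9E\subset Q_b$, and (6.3) gives
$$\Phi(a)\le\tfrac12\Phi(b)+C(b-a)^{-\alpha-\alpha/\beta_1}H.$$
Since $u$ is bounded, (I1) gives $\Phi(0)\le CH$. As $Q_0=(T,2T]\times\lambda_0B$, the proof is complete. ∎

**Remark 6.2.** Lemma 2.1 holds for supersolutions, with the same proof. Running Step 1 with the balls $\lambda B$, $\lambda\le1/(2K)$, and with $T=W(\lambda B)$ therefore gives Liu's (wPH₁). Conversely, (wPH₁) contains (wPH) as a special case. So either condition may be used in Theorem 1(d).

## 7. Necessity

In this section we assume only what is stated. The function
$$u^B(t)=1\quad(t\le0),\qquad u^B(t)=P_t^B1\quad(t>0)$$
is caloric in every cylinder over $B$. We use the following intermediate condition.

**(R)** There are $\eta,c\in(0,1)$ such that for every admissible $B$ and bounded $f\ge0$, with $\lambda=1/W(B)$,
$$\lambda G^B_\lambda f\ge\frac c{\mu(B)}\int_{\eta B}f\,d\mu\quad\text{a.e. on }\eta B.$$

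**Lemma 7.1.** (VD)+(R) *implies* (PI) *and* (Cap).

*Proof.* Put $S=\lambda G_\lambda^B$, $h=S1$ and $\mathcal Q(f,g)=\mathcal E(f,g)+\lambda(f,g)$. Then $\mathcal Q(Sf,\varphi)=\lambda(f,\varphi)$ for $\varphi\in\mathcal F(B)$.

Let $f\in\mathcal F\cap C_c(M)$. Since $0\le h\le1_B$ q.e., (2.1) gives
$$\mathcal Q(fh)\le\mathcal Q(h,f^2h)+\mathcal E_B(f)=\lambda(f^2,h)+\mathcal E_B(f).$$
Consequently
$$0\le\mathcal Q(Sf-fh)\le\lambda(f,Sf)-\lambda(f^2,h)+\mathcal E_B(f).$$
Let $\pi$ be the symmetric measure on $B\times B$ with $\iint f_1(x)f_2(y)\,d\pi=(f_1,Sf_2)$ [FOT, Lemma 1.4.1]. By (R), $\pi\ge c\mu(B)^{-1}\mu\otimes\mu$ on $\eta B\times\eta B$. Using (VD), we get
$$W(B)\mathcal E_B(f)\ge(f^2,h)-(f,Sf)=\frac12\iint(f(x)-f(y))^2d\pi\ge c\int_{\eta B}(f-f_{\eta B})^2d\mu .$$
By density, (PI) holds with $\Lambda=1/\eta$.

For (Cap), note that $h\ge c$ on $\eta B$ and $\mathcal Q(h)\le\mathfrak c(B)$. Let $R$ be the radius of $B$, and let $X$ be the closure of $\frac12B$. Cover $X$ by boundedly many balls $\eta B_i$, where $B_i$ has radius $R/4$ and centre in $X$. A constant multiple of the sum of the corresponding functions $h$ is an element $\psi\in\mathcal F(B)$ with $\psi\ge1$ near $X$ and $\mathcal Q(\psi)\le C\mathfrak c(B)$.

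For a regular form, the capacity of a compact set can be computed with continuous compactly supported functions [FOT, Lemma 2.2.7]. Apply this to $(\lambda^{-1}\mathcal E,\mathcal F(B))$ and truncate to obtain (Cap). ∎

**Lemma 7.2.** (wPH) *implies* (R), *and* (PHI⁰) *implies* (VD).

*Proof.* Assume (wPH), which follows from (PHI⁰). The function $\ell(t)=\operatorname{einf}_{\lambda_0B}u^B(t)$ is non-increasing, and $\ell(0)=1$. Applying (wPH) to time translates of $u^B$ gives $\ell(t)\le C\ell(t+(\delta_4-\delta_2)T)$. Hence, for every $L>0$ and every admissible $B$,
$$P_t^B1\ge c_L\quad\text{on }\lambda_0B\quad\text{for }t\le LW(B).\tag{7.1}$$

For bounded $f\ge0$ and $s\le\delta_2T$, it follows that
$$\int_{\lambda_0B}P_s^Bf\,d\mu\ge(f,P_s^{\lambda_0B}1)\ge c\int_{\lambda_0^2B}f\,d\mu .$$
By (wPH), $P_t^Bf\ge c\mu(B)^{-1}\int_{\lambda_0^2B}f\,d\mu$ on $\lambda_0B$ for $t\in(\delta_3T,\delta_4T]$. Integrating against $\lambda e^{-\lambda t}$ gives (R).

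Now assume (PHI⁰), and let $D=\frac12\lambda_0B$. By (7.1) for $D$,
$$c\le\operatorname*{esup}_{\lambda_0B}P^B_{\delta_2T}1_D\le C\operatorname*{einf}_{\lambda_0B}P^B_{\delta_4T}1_D\le C\frac{\mu(D)}{\mu(2D)}.$$
This is (VD) for $r<\lambda_0\bar R/2$. If $\bar R<\infty$, then $M$ is compact. In that case $\mu(M)<\infty$ and $\inf_xV(x,\lambda_0\bar R/2)>0$, which covers the remaining radii, with a constant that may depend on $(M,d,\mu)$. ∎

**Lemma 7.3.** (PHI⁰) *implies* (UJS).

*Proof.* (VD) holds by Lemma 7.2. Let $B$ be admissible and $0\le f\in\mathcal F\cap C_c(M\setminus\overline B)$. For $t_*=\delta_2T$ and $0<h<t_*$, define
$$u(t)=\begin{cases}0,&t\le t_*-h,\\ P_{t-t_*+h}f,&t_*-h<t\le t_*,\\ P^B_{t-t_*}(1_BP_hf),&t>t_*.\end{cases}$$
Since $f=0$ on $B$, this function is continuous in $L^2(B)$, and so it is caloric over $B$. By (PHI⁰) and (VD),
$$\operatorname*{esup}_{\lambda_0B}P_hf\le \frac C{\mu(B)}\int_BP_hf\,d\mu .$$

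Take $0\le g\in\mathcal F\cap C_c(\lambda_0B)$. Take also $\chi\in\mathcal F\cap C_c(M\setminus\operatorname{supp}f)$ with $1_{\overline B}\le\chi\le1$. Then
$$(P_hf,g)\le C\mu(B)^{-1}\|g\|_1(P_hf,\chi).$$
As $h\downarrow0$, we have $h^{-1}(P_hf,g)\to-\mathcal E(f,g)=2\iint g(x)f(y)\,dj$, and likewise for $\chi$. Let the support of $\chi$ shrink to $\overline B$. Since $f$ and $g$ are arbitrary,
$$j(dx,dy)\le\frac C{\mu(B)}\,\mu(dx)\,j(\overline B\times dy)\quad\text{on }\lambda_0B\times\overline B^{\,c}.\tag{7.2}$$

Use the admissible balls with rational radii and centres in a countable dense set. The corresponding products in (7.2) cover the complement of the diagonal. Hence $j(N\times M)=0$ for every $\mu$-null set $N$. By symmetry, $j(\overline B\times\cdot)\ll\mu$.

Now (7.2) shows that $j$ has a density $J$ with respect to $\mu\otimes\mu$. Outside a single null set, and for all these balls,
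$$J(x,y)\le\frac C{\mu(B)}\int_{\overline B}J(z,y)\,d\mu(z)\qquad(x\in\lambda_0B,\ y\notin\overline B).$$
Given $r\le d(x,y)/2$, choose such a ball with radius in $(r/4,r/2)$ and $x\in\lambda_0B$. Then $\overline B\subset B(x,r)$ and $\mu(B)\ge cV(x,r)$. This proves (UJS). ∎

**Lemma 7.4.** (VD)+(PHR) *implies* (PI), (Cap) *and* (AT).

*Proof.* Let $B=B(x_0,R)$ be admissible. Applying (PHR) to $u^B$ gives
$$1-P_t^B1\le C(r/R)^\zeta\quad\text{on }B(x_0,r),\qquad 0<t<W(x_0,r),\ r\le R.\tag{7.3}$$
Choose $\eta_1\in(0,1)$ with $C\eta_1^\zeta\le\frac14$, where $C$ is the constant in (PHR). Choose $\eta_2\in(0,\eta_1)$ so that $2W(\eta_2B)\le W(\eta_1B)$ for all balls $B$. Put $\eta=\eta_1\eta_2$.

**Proof of (PI) and (Cap).** Let $\frac12W(\eta_1B)<t<W(\eta_1B)$. By (PHR) on $\eta_2B$, for every $|h|\le1$ the oscillation of $P_t^Bh$ on $\eta B$ is at most $\frac14$. Let $f,g$ be bounded probability densities vanishing off $\eta B$. By duality and (7.3),
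$$\|P_t^Bf-P_t^Bg\|_1\le\tfrac14,\qquad\|P_t^Bf\|_1\ge\tfrac34 .$$
Thus $\int (P_t^Bf\wedge P_t^Bg)\,d\mu\ge\frac12$. By the Cauchy–Schwarz inequality,
$$(P^B_{2t}f,g)\ge\int_B(P_t^Bf\wedge P_t^Bg)^2d\mu\ge\frac1{4\mu(B)}.$$
Integrating in $t$ gives (R). Lemma 7.1 then gives (PI) and (Cap).

**Proof of (AT).** Let $r\le\eta_1R/2$, $U=B(x_0,r/\eta_1)$ and $t=W(x_0,r)/2$. By (7.3) for the ball $U$, we have $P^U_\tau1\ge\frac34$ q.e. on $B(x_0,r)$ for $0<\tau\le t$.

The function $1-u^B$ is non-negative and caloric, and at positive times it equals $1$ q.e. on $B^c$. Apply Lemma 2.1 to it with $s=0$, $D=B$ and $g=1_U$. Together with (7.3), this gives
$$\tfrac32\,t\;j(B(x_0,r)\times B^c)\le\int_U(1-P_t^B1)\,d\mu\le C(r/R)^\zeta V(x_0,r).$$
This is (AT) with $\theta=\zeta$ for these radii. For $\eta_1R/2<r\le R/2$, use
$$j(\tfrac12B\times B^c)\le\mathcal E(\phi)\le C\mathfrak c(B),$$
with $\phi$ from (Cap). For $R\ge\bar R$, the set $B(x_0,R)^c$ is empty. ∎

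## 8. Proofs of the theorems

**Proof of Theorem 2.** Proposition 5.3 shows that (PI)+(Cap)+(AT) implies (PHR) and (wPH). Lemma 7.4 shows that (PHR) implies (PI)+(Cap)+(AT). Lemmas 7.2 and 7.1 show that (wPH) implies (PI)+(Cap). ∎

**Proof of Theorem 1.** The implications (c)⇒(b)⇒(a) are immediate. Lemmas 7.2 and 7.3 give (a)⇒(d). Lemmas 7.2 and 7.1 give (d)⇒(f). Proposition 6.1 is (f)⇒(c). Finally, (e)⇔(f) follows from Theorem 2 and Lemma 2.2. ∎
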